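# A short proof of the entropy bound for logarithmic modes

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a closed $d$-manifold with Anosov geodesic flow, we show that the semiclassical measures of quasimodes of width $\epsilon h/|\log h|$ satisfy $H_{KS}(\mu)\ge\frac12\int\log J^u\,d\mu-\frac{d-1}2\epsilon$. This implies Eswarathasan's theorem on logarithmic modes. The proof consists of one application of the three-lines theorem and a WKB estimate for spherical waves, both given in full.

## 1. Introduction

Let $M$ be a closed Riemannian manifold of dimension $d\ge2$ whose geodesic flow $g^t$ on $SM\simeq S^*M$ is Anosov. Put
$$P=-\tfrac12h^2\Delta,\qquad L=|\log h|,\qquad J_t(\rho)=\big|\det Dg^t|_{E^u(\rho)}\big|,\qquad J^u=J_1 .$$
A sequence of unit vectors $\psi_h\in L^2(M)$, $h\to0$, has *semiclassical measure* $\mu$ if $\langle \mathrm{Op}_h(a)\psi_h,\psi_h\rangle\to\int a\,d\mu$ for all $a\in C_c^\infty(T^*M)$. Write $H_{KS}(\mu)$ and $H_{top}$ for the Kolmogorov–Sinai and topological entropies of $g^1$, and set
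$$\sigma(\mu)=\int\log J^u\,d\mu,\qquad \Lambda=\sup\log J^u,\qquad \lambda_{\max}=\lim_{t\to\infty}\tfrac1t\sup\log\|Dg^t\| .$$

### Known results

For eigenfunctions, Anantharaman [A] proved that $H_{KS}(\mu)>0$. Anantharaman, Koch and Nonnenmacher [AKN], improving on [AN], proved
$$H_{KS}(\mu)\ge\sigma(\mu)-\tfrac12(d-1)\lambda_{\max}.$$
Anantharaman and Nonnenmacher conjectured the stronger bound $H_{KS}(\mu)\ge\frac12\sigma(\mu)$, which Rivière [R] proved for surfaces. See the surveys [N1, N2].

Eswarathasan [E] considered *$\epsilon$-logarithmic modes*, that is, unit vectors spectrally supported in $|P-\frac12|\le\epsilon h/L$. His main theorem states that, for $0<\epsilon<1$,
$$H_{KS}(\mu)\ge\sigma(\mu)-\frac{(d-1)\lambda_{\max}}2-\frac32H_{top}\frac{\epsilon}{\lambda_{\max}}-\Lambda\left(\frac{2\epsilon}{\lambda_{\max}}+\frac{\epsilon^2}{\lambda_{\max}^2}\right).\tag{1}$$
Some loss in $\epsilon$ is necessary for quasimodes: for large $\epsilon$, quasimodes of width $\epsilon h/L$ can concentrate on a closed geodesic [EN].

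### The result

**Theorem 1.** *Let $\epsilon\ge0$, and let $\psi_h$ be unit vectors with semiclassical measure $\mu$ such that $\|(P-\frac12)\psi_h\|\le(\epsilon+o(1))h/L$. Then*
$$H_{KS}(\mu)\ \ge\ \frac12\int\log J^u\,d\mu-\frac{d-1}2\,\epsilon .$$

**Theorem 1 implies (1).** Logarithmic modes satisfy the hypothesis. Put $D=(d-1)\lambda_{\max}$, and note that $0\le\sigma\le\min(D,\Lambda)$. If $\sigma\le D/2$, the right side of (1) is at most $0$ and there is nothing to prove. Otherwise $D/2<\Lambda$, so
$$H_{KS}(\mu)\ge\frac\sigma2-\frac D2\,\frac{\epsilon}{\lambda_{\max}}\ge\sigma-\frac D2-\Lambda\frac{\epsilon}{\lambda_{\max}},$$
which is stronger than (1). ∎

Theorem 1 allows every $\epsilon$ and needs no spectral support condition. In curvature $-1$ it gives positive entropy for all $\epsilon<1$, whereas (1) requires $\epsilon<0.137\ldots$ on surfaces. The case $\epsilon=0$ is the Anantharaman–Nonnenmacher conjecture, which to my knowledge was open in variable curvature for $d\ge3$.

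### What is simpler

The proofs in [AN, AKN, N1, R, E] bound a quantum entropy at the Ehrenfest time and then return to bounded times by approximate subadditivity. This route uses Egorov's theorem for logarithmic times, exotic symbol classes, nested sharp energy cutoffs and a microlocal entropic uncertainty principle. In [E] one must also compare the entropies of $\psi_h$ and of its time translates, and count cylinders.

None of these steps occurs here. We put weights on a *fixed* partition, interpolate a power of the weighted propagator, and read off the entropy of that partition directly (Lemma 2). The one ingredient we retain is a hyperbolic dispersive estimate (Proposition 3). It is quoted in [E]. Here it is proved, in a weaker form that suffices.

**Credit.** The dispersive estimate and its proof by WKB are due to Anantharaman [A]; see also [AN]. Working on the universal cover goes back to Bérard [B], and summing the estimate over words is as in [NZ]. Obtaining entropy bounds by interpolation is the idea of [MU], brought to this subject in [AN]. Interpolating a product of many factors is as in [SBT].

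## 2. Standard facts

Let $U(t)=e^{-it(P-1/2)/h}$, and let $\pi:SM\to M$ be the projection. Fix $\tau>0$ such that $1/\tau$ is an integer and $4\tau$ is less than the injectivity radius. We use three textbook facts.

**(F1) Anosov geometry** ([K]; [P, Ch. 2]). The manifold $M$ has no conjugate points. The bundles $E^s,E^u$ are continuous and have rank $d-1$. Their sum contains the vertical bundle $\ker D\pi$, and each of them meets it only in $0$.

**(F2) Short-time parametrix** ([S, §5.1]; [BGT, Lemma 2.3], after complex conjugation). On any closed manifold there are $r_0>0$ and a Schwartz function $\varphi$ with $\varphi(0)=1$ such that, for every $k$,
$$\varphi(\sqrt{-\Delta}-h^{-1})f=h^{-\frac{d-1}2}\int_Me^{i\,\mathrm{dist}(\cdot,y)/h}a_h(\cdot,y)f(y)\,dy+O_{L^2}(h^k\|f\|).$$
Here $a_h$ is bounded in $C^\infty(M\times M)$ and supported in $\{2r_0\le\mathrm{dist}\le\tau\}$.

Let $\mathcal H_h$ be the spectral subspace $|P-\frac12|\le ch$. We fix $c>0$ so small that $|\varphi(\sqrt{-\Delta}-h^{-1})|\ge\frac12$ on it. The component of $\psi_h$ orthogonal to $\mathcal H_h$ has norm $O(1/L)$. Removing it and renormalizing preserves both $\mu$ and the hypothesis of Theorem 1. **We therefore assume $\psi_h\in\mathcal H_h$.**

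**(F3) Fixed-time calculus** ([Z, Chs. 5, 11, 15]). The measure $\mu$ is a $g^t$-invariant probability measure on $SM$. For fixed $m$ and $f_0,\dots,f_m\in C^\infty(M)$, Egorov's theorem and the composition formula give
$$\|f_mU(\tau)f_{m-1}\cdots U(\tau)f_0\psi_h\|^2\longrightarrow\int\prod_{k=0}^m|f_k(\pi g^{k\tau}\rho)|^2\,d\mu(\rho).$$

## 3. The interpolation lemma

**Lemma 2.** *Let $V$ be a unitary operator on a Hilbert space. Let $A_\alpha\ge0$ be finitely many operators with $\sum A_\alpha=I$, and let $w_\alpha\in\mathbb R$. Put*
$$V_z=V\sum_\alpha e^{zw_\alpha}A_\alpha,\qquad W=\sum_\alpha w_\alpha A_\alpha .$$
*Let $\psi$ be a unit vector with $\|V\psi-\psi\|\le\eta$, where $0<\eta\le1$. Suppose that $\|V_z^nf\|\le R\|f\|$ whenever $\operatorname{Re}z=1$, $1\le n\le N$ and $f\in\operatorname{span}(\psi,V\psi)$. Then*
$$\langle W\psi,\psi\rangle\le\frac12\Big(\eta+\frac1N\Big)\log(1+2NR^2).$$

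If $V\psi=\psi$, the idea is to apply the three-lines theorem to $V_z^N\psi$ and differentiate at $z=0$, which gives $N\langle W\psi,\psi\rangle\le\log R$. In general we add a small source term that keeps $\psi$ stationary.

*Proof.* For $\operatorname{Re}z=0$ the operator $V_z$ is a contraction, because
$$\Big|\sum_\alpha e^{zw_\alpha}\langle A_\alpha f,f'\rangle\Big|\le\sum_\alpha\|A_\alpha^{1/2}f\|\,\|A_\alpha^{1/2}f'\|\le\|f\|\,\|f'\|.$$
Put $\beta=1-\eta$ and $u=\psi-\beta V\psi$. Then
$$\|u\|^2=\eta^2+\beta\|V\psi-\psi\|^2\le\eta(1-\beta^2)\le2\eta^2 .$$
Define entire vector-valued functions of $z$ by
$$x_0=\psi,\qquad x_{n+1}=\beta V_zx_n+u,\qquad y_n=\frac{V_zx_n-\beta x_{n+1}}{\sqrt{1-\beta^2}},$$
and let $F(z)=(x_N,y_0,\dots,y_{N-1})$. This function is bounded on the strip $0\le\operatorname{Re}z\le1$. Apply the identity
$$\|a-\beta b\|^2-\|b-\beta a\|^2=(1-\beta^2)(\|a\|^2-\|b\|^2)$$
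to $a=V_zx_n$ and $b=x_{n+1}$, and sum over $n$. The result is
$$\|F(z)\|^2=\Phi+\sum_{n=0}^{N-1}\big(\|V_zx_n\|^2-\|x_n\|^2\big),\qquad \Phi:=1+\frac{N\|u\|^2}{1-\beta^2}\in[1,1+N\eta].\tag{2}$$

On $\operatorname{Re}z=0$, (2) gives $\|F\|^2\le\Phi$. On $\operatorname{Re}z=1$, for $n<N$,
$$\|V_zx_n\|=\Big\|\beta^nV_z^{n+1}\psi+\sum_{k<n}\beta^kV_z^{k+1}u\Big\|\le R\big(\beta^n+\sqrt2(1-\beta^n)\big)\le\sqrt2R,$$
so $\|F\|^2\le\Phi(1+2NR^2)$ there. By the three-lines theorem,
$$\|F(s)\|^2\le\Phi\,(1+2NR^2)^s\qquad(0\le s\le1).$$

At $z=0$ every $x_n$ equals $\psi$. Also $V_s^*V_s=I+2sW+O(s^2)$ for real $s$. Hence (2) gives
$$\|F(s)\|^2=\Phi+2sN\langle W\psi,\psi\rangle+O(s^2).$$
Comparing derivatives at $s=0$ yields $2N\langle W\psi,\psi\rangle\le\Phi\log(1+2NR^2)$. ∎

## 4. Proof of Theorem 1

Cover $M$ by finitely many open sets $O_i$ of diameter at most $\delta\le\tau$. Choose $\chi_i\in C_c^\infty(O_i;[0,1])$ with $\sum\chi_i^2=1$. Fix $m\ge1$, and put $T=m\tau$ and $V=U(T)$. For a word $\alpha=(\alpha_0,\dots,\alpha_m)$ define
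$$\Pi_\alpha=\chi_{\alpha_m}U(\tau)\chi_{\alpha_{m-1}}\cdots U(\tau)\chi_{\alpha_0},\qquad A_\alpha=\Pi_\alpha^*\Pi_\alpha ,$$
$$\mathcal C_\alpha=\{\rho\in SM:\pi g^{k\tau}\rho\in O_{\alpha_k}\text{ for }0\le k\le m\},\qquad J(\alpha)=\inf_{\mathcal C_\alpha}J_T .$$
Set $J(\alpha)=1$ if $\mathcal C_\alpha$ is empty. Summing successively over $\alpha_m,\dots,\alpha_0$ shows that $\sum A_\alpha=I$ exactly. By (F3),
$$\langle A_\alpha\psi_h,\psi_h\rangle\longrightarrow p_\alpha:=\int\prod_{k=0}^m\chi_{\alpha_k}^2(\pi g^{k\tau}\rho)\,d\mu(\rho).$$

The following estimate is proved in Section 5.

**Proposition 3.** *Fix the data above and $K>0$. There is $C$ such that, for small $h$, all $1\le n\le KL$, all words $\alpha^1,\dots,\alpha^n$ and all $f\in\mathcal H_h$,*
$$\|VA_{\alpha^n}\cdots VA_{\alpha^1}f\|\le L^Ch^{-\frac{d-1}2}\prod_{j=1}^nJ(\alpha^j)^{-1/2}\,\|f\| .$$

**Step 1: the entropy of $p$.** Let $(q_\alpha)$ be any strictly positive probability vector, and take
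$$w_\alpha=\log q_\alpha+\tfrac12\log J(\alpha).$$
Then $\sum e^{w_\alpha}J(\alpha)^{-1/2}=1$. Expand $V_z^n$ as a sum over words and apply Proposition 3. Since $\psi_h$ and $V\psi_h$ lie in $\mathcal H_h$, the hypothesis of Lemma 2 holds with
$$N=\lfloor KL\rfloor,\qquad R=L^Ch^{-(d-1)/2}.$$
For any $\epsilon'>\epsilon$ and small $h$ we may take $\eta=T\epsilon'/L$, because $\|V\psi_h-\psi_h\|\le\frac Th\|(P-\frac12)\psi_h\|$. Moreover $\log(1+2NR^2)=(d-1+o(1))L$. Letting $h\to0$ in Lemma 2 gives
$$\sum_\alpha p_\alpha\Big(\log q_\alpha+\tfrac12\log J(\alpha)\Big)\le\frac{d-1}2\Big(T\epsilon'+\frac1K\Big).$$
Now let $K\to\infty$, $\epsilon'\to\epsilon$ and $q\to p$. We obtain
$$-\sum_\alpha p_\alpha\log p_\alpha\ge\frac12\sum_\alpha p_\alpha\log J(\alpha)-\frac{d-1}2\,T\epsilon .\tag{3}$$

**Step 2: sharp cutoffs.** Let $B_i=O_i\setminus\bigcup_{j<i}O_j$. We can choose the cutoffs so that $\chi_i^2\to1_{B_i}$ pointwise. Indeed, take
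$$\chi_i=\sin\theta_i\prod_{j<i}\cos\theta_j,\qquad\theta_i\in C_c^\infty(O_i;[0,\tfrac\pi2]),$$
where the sets $\{\theta_i=\frac\pi2\}$ cover $M$ and increase to $O_i$. The numbers $J(\alpha)$ do not depend on the cutoffs. By dominated convergence, (3) therefore holds with
$$p_\alpha=\mu(B_\alpha),\qquad B_\alpha=\bigcap_{k=0}^mg^{-k\tau}\pi^{-1}B_{\alpha_k}\subset\mathcal C_\alpha .$$

**Step 3: conclusion.** The map $\rho\mapsto(\pi\rho,\pi g^\tau\rho)$ is a continuous injection of the compact space $SM$, and $J_\tau$ is continuous. So the oscillation of $\log J_\tau$ on each set $\pi^{-1}O_i\cap g^{-\tau}\pi^{-1}O_j$ is at most some $\omega(\delta)$, where $\omega(\delta)\to0$ as $\delta\to0$.

By the chain rule, $\log J(\alpha)\ge\log J_T-m\omega(\delta)$ on $\mathcal C_\alpha$. By invariance, $\int\log J_T\,d\mu=T\sigma(\mu)$. Thus (3) gives
$$-\frac1m\sum_\alpha\mu(B_\alpha)\log\mu(B_\alpha)\ge\tau\Big(\frac{\sigma(\mu)}2-\frac{d-1}2\epsilon\Big)-\frac{\omega(\delta)}2 .$$
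As $m\to\infty$, the left side tends to the entropy of $g^\tau$ relative to the partition $\{\pi^{-1}B_i\}$, which is at most $\tau H_{KS}(\mu)$. Letting $\delta\to0$ proves Theorem 1. ∎

## 5. Proof of the dispersive estimate

Constants in this section may depend on $M$, $\tau$, the cover, the cutoffs, $m$ and $K$. They are uniform in all other parameters, in particular in $h$, $n$ and the words. We write $\asymp$ for comparability up to such constants.

### 5.1. Spheres in the universal cover

Let $X$ be the universal cover of $M$, and let $y\in X$. By (F1), $\exp_y$ is a diffeomorphism. On $X\setminus\{y\}$ put $r=\mathrm{dist}(y,\cdot)$ and $Y=\nabla r$. Let $\kappa_t$ be the flow of $Y$, so that
$$\kappa_t(\exp_yrv)=\exp_y(r+t)v\qquad(v\in S_yX).$$
Write the volume form in polar coordinates as $\Theta\,dr\,dv$. Then $Y\log\Theta=\Delta r$.

We work in $\Omega=\{r_0<r<KTL+2\tau\}$. Call a family of functions or tensors $f$ *tame* if, for every $k\ge0$, it satisfies a uniform bound $|\nabla^kf|\le C_kL^{C_k}$.

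**Lemma 4.** *The following hold uniformly in $y$ and in $t\ge-T$.*

*(a) On $\Omega$ we have $\Theta(\exp_yrv)\asymp J_r(v)$ and $|\nabla^2r|\le C$. On $\Omega\cap\kappa_t\Omega$ we have $\|D\kappa_{-t}\|\le C$.*

*(b) The functions $r$ and $\log\Theta$ are tame on $\Omega$. If a function $f$ is tame on $\Omega$, then $f\circ\kappa_{-t}$ is tame on $\Omega\cap\kappa_t\Omega$.*

*Proof.* (a) Let $\xi=\xi^u+\xi^s$ be a vertical vector at $v\in S_yX$. By (F1) and compactness, $|\xi^u|\asymp|\xi|$. The field $Z(r)=D\pi\,Dg^r\xi$ is a perpendicular Jacobi field with $Z(0)=0$. In the Sasaki metric, $|Dg^r\xi|^2=|Z|^2+|Z'|^2$. We claim that
$$|Z(r)|\asymp|Dg^r\xi|\asymp|Dg^r\xi^u|\qquad(r\ge r_0).\tag{4}$$
For large $r$, this holds because $Dg^r\xi^s$ is exponentially smaller than $Dg^r\xi^u$ and $D\pi$ is uniformly injective on $E^u$. For bounded $r\ge r_0$, it follows from compactness and the absence of conjugate points.

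Since $\Theta$ is the Jacobian of $\xi\mapsto Z(r)$, (4) gives $\Theta\asymp J_r(v)$. Since $\nabla_ZY=Z'$ and $\nabla_YY=0$, it also gives $|\nabla^2r|\le C$. Finally, $D\kappa_{-t}$ preserves $Y$ and sends $Z(r)$ to $Z(r-t)$. It is therefore bounded, by (4) and because $Dg^{-t}|_{E^u}$ is bounded for $t\ge-T$.

(b) Let $\mathcal L_Y$ be the Lie derivative. Any time-dependent covariant tensor $S_t$ satisfies
$$S_t=\kappa_{-t}^*S_0+\int_0^t\kappa_{s-t}^*(\partial_s+\mathcal L_Y)S_s\,ds .\tag{5}$$
Along radial segments in $\Omega$ we have $|t|=O(L)$, and for $t\ge-T$ the pullbacks are bounded by (a). So if $S_0$ and $(\partial_s+\mathcal L_Y)S_s$ are bounded by powers of $L$, then so is $S_t$.

Recall that
$$(\mathcal L_YS)_{i_1\dots i_k}=Y^a\nabla_aS_{i_1\dots i_k}+\sum_l(\nabla_{i_l}Y^a)S_{i_1\dots a\dots i_k}.$$
In the Leibniz expansion of $\nabla^k(Y^a\nabla_af)$, the terms with at most one derivative on $Y$ thus add up to $\mathcal L_Y\nabla^kf$, once the derivatives are reordered by the Ricci identity. Hence
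$$\nabla^k(Yf)=\mathcal L_Y\nabla^kf+\sum_{j=2}^k\nabla^jY*\nabla^{k+1-j}f+\sum_{j=1}^{k-1}\mathcal R_{kj}*\nabla^jf .\tag{6}$$
Here $*$ denotes a sum of contractions, and the $\mathcal R_{kj}$ are bounded tensors built from the curvature and its derivatives.

First take $f=r$ and $k\ge3$. The left side of (6) vanishes, since $Yr=|\nabla r|^2=1$. By the symmetry of $|\nabla r|^2$ in its two factors, the terms $j=k-1,k$ of the first sum form a second copy of $\mathcal L_Y\nabla^kr$, up to curvature terms of the same kind. So $\mathcal L_Y\nabla^kr$ is a polynomial in $\nabla r,\dots,\nabla^{k-1}r$ with bounded coefficients. On $r_0\le r\le r_0+1$, all derivatives of $r$ and $\log\Theta$ are bounded because $M$ is compact. Apply (5) starting from this region. Induction on $k$, beginning with (a), shows that $r$ is tame. Hence $Y$ is tame.

Now (6) shows that, for any function $F(t,x)$,
$$(\partial_t+\mathcal L_Y)\nabla^kF-\nabla^k(\partial_t+Y)F$$
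is linear in the $\nabla^jF$ with $j<k$, and has tame coefficients. The same induction therefore applies to $F=\log\Theta$, for which $(\partial_t+Y)F=\Delta r$. It also applies to $F=f\circ\kappa_{-t}$, for which $(\partial_t+Y)F=0$ and $F|_{t=0}=f$. ∎

### 5.2. Proof of Proposition 3

Put $G=VA_{\alpha^n}\cdots VA_{\alpha^1}$ and $\mathbf J=\prod_jJ(\alpha^j)$. Then $\|G\|\le1$. Also $\mathbf J\le h^{-C}$, so errors $O(h^k)$ with $k$ large are negligible.

Every $f\in\mathcal H_h$ equals $\varphi(\sqrt{-\Delta}-h^{-1})f_1$ with $\|f_1\|\le2\|f\|$. By (F2) and Minkowski's inequality, it suffices to prove, uniformly in $y$, that
$$\|Gu\|\le L^C\mathbf J^{-1/2}\qquad\text{for }u=e^{i\,\mathrm{dist}(\cdot,y)/h}a,\quad a=a_h(\cdot,y).\tag{7}$$
Choose a lift of $y$ to $X$, and lift $a$ to the ball of radius $\tau$ around it. Lift the cutoffs periodically.

**The evolution.** Read $G$ from right to left. Each factor $V\Pi_\alpha^*\Pi_\alpha$ runs the Schrödinger flow forward, backward and forward again, for time $T$ each, with cutoffs inserted on the first two legs. Parametrize the whole process by $s\in[0,3nT]$, and let $t(s)$ be the net elapsed time. Then
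$$t'=\pm1,\qquad0\le t(s)\le nT=t(3nT),\qquad t(s)-t(s_1)\ge-T\quad\text{for }s_1\le s .\tag{8}$$
Thus $Gu$ is obtained from $u$ by solving
$$\Big(\partial_s+\frac ih\,t'(s)\big(P-\tfrac12\big)\Big)u(s)=0\tag{9}$$
and multiplying, at each $s=l\tau$, by a cutoff $\phi_l$. Each $\phi_l$ is $1$, some $\chi_i$ or some $\chi_i^2$.

**The WKB solution.** Let $Q=\Theta^{1/2}\Delta\,\Theta^{-1/2}$. This differential operator has tame coefficients, by Lemma 4(b). From $|\nabla r|=1$ and $Y\log\Theta=\Delta r$ we get the exact identity
$$\frac ih\big(P-\tfrac12\big)\big(e^{ir/h}\Theta^{-1/2}b\big)=e^{ir/h}\Theta^{-1/2}\Big(Yb-\frac{ih}2Qb\Big).\tag{10}$$
The transport equation $(\partial_s+t'Y)b=0$, with the cutoffs inserted, is solved from $s_1$ to $s$ by
$$\mathcal T(s,s_1)b=\big(b\circ\kappa_{t(s_1)-t(s)}\big)\prod_{s_1<l\tau\le s}\phi_l\circ\kappa_{t(l\tau)-t(s)} .$$
Define
$$b_0(s)=\mathcal T(s,0)\big(\phi_0\Theta^{1/2}a\big),\qquad b_{j+1}(s)=\frac i2\int_0^s\mathcal T(s,s_1)\,Qb_j(s_1)\,t'(s_1)\,ds_1 .$$
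Since $Q$ does not enlarge supports, every $b_j(s)$ is supported in $\kappa_{t(s)}\Sigma_s\subset\Omega$, where
$$\Sigma_s=\{x\in\operatorname{supp}a:\ \kappa_{t(l\tau)}x\in\operatorname{supp}\phi_l\text{ whenever }0\le l\tau\le s\}.$$
We need three properties of this construction.

*(i) Each $b_j(s)$ is tame, uniformly in $s$.* By (8) and Lemma 4(b), each composition in $\mathcal T(s,s_1)$ preserves tameness. There are $O(L)$ cutoff factors, all bounded by $1$. A $k$-th derivative of their product has $O(L^k)$ terms, each with at most $k$ differentiated factors, so the product is tame. The claim follows by induction on $j$.

*(ii) The set $\kappa_{t(s)}\Sigma_s$ projects injectively to $M$.* Let $x,x'\in\Sigma_s$. Whenever $0\le k\tau\le t(s)$, the points $\kappa_{k\tau}x$ and $\kappa_{k\tau}x'$ project into a common $O_i$. If their distance in $X$ is at most $3\tau$, it equals the distance of their projections, and so is at most $\tau$. The distance starts at no more than $2\tau$, and it grows by at most $2\tau$ in time $\tau$. By induction, $\kappa_{t(s)}\Sigma_s$ has diameter at most $3\tau$, which is less than the injectivity radius.

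*(iii) We have $\Theta\ge\mathbf J/C$ on the final support $\kappa_{nT}\Sigma_{3nT}$.* Let $x=\exp_y(rv)\in\Sigma_{3nT}$, so that $r\le\tau$. Let $\rho\in SM$ be the projection of $g^rv$. Then $g^{(j-1)T}\rho\in\mathcal C_{\alpha^j}$ for every $j$. Lemma 4(a) gives
$$\Theta(\kappa_{nT}x)\asymp J_{r+nT}(v)\asymp\prod_{j=1}^nJ_T(g^{(j-1)T}\rho)\ge\mathbf J .$$

**Conclusion.** Let $u_k(s)$ be the function on $M$ obtained by summing
$$e^{ir/h}\,\Theta^{-1/2}\sum_{j=0}^kh^jb_j(s)$$
over the deck group. By (ii), at most one translate is nonzero at each point. The function $u_k(s)$ has the same initial value as $u(s)$ and is multiplied by the same cutoffs. By (10), it solves (9) up to the projection to $M$ of
$$-\tfrac i2\,t'\,h^{k+1}e^{ir/h}\Theta^{-1/2}Qb_k .$$
By (i), (ii) and the bound $\Theta\ge1/C$ from Lemma 4(a), this error has $L^2(M)$ norm $O(h^{k+1}L^{C_k})$.

The propagator is unitary, the cutoffs are contractions, and $3nT=O(L)$. Duhamel's formula therefore gives
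$$\|Gu-u_k(3nT)\|=O(h^k).$$
By (i)–(iii), $\sup_M|u_k(3nT)|\le L^{C_k}\mathbf J^{-1/2}$ for small $h$, after enlarging $C_k$. Fixing $k$ large proves (7), and hence Proposition 3. ∎

This completes the proof of Theorem 1 and of (1).
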